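\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{const}[subsection]{Construction}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Bl}{\mathrm{Bl}}

\begin{document}
\title{Unirational loci of smooth projective families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over an algebraically closed field of odd characteristic, we prove that every constructible set is, cdh locally, both the unirational locus and the rationally connected locus of a smooth projective family. In particular, neither property specializes in any odd characteristic. The proof replaces degenerating Kummer covers with log smooth compactifications of systems of Artin-Schreier equations.
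\end{abstract}
\maketitle

\section{Introduction}

Let $X\to T$ be a smooth projective family of varieties. A theorem of Matsusaka \cite{Mat} says that ruledness passes from the geometric generic fiber to the special fibers. The same is true of uniruledness and rational chain connectedness \cite[Chapter IV]{Kol}. In characteristic $0$, it is true of rational connectedness by Koll\'ar-Miyaoka-Mori \cite{KMM}, of stable rationality by Nicaise-Shinder \cite{NS}, and of rationality by Kontsevich-Tschinkel \cite{KT}.

\

Unirationality is missing from this list. In odd characteristic, Shioda \cite{Sh77} proved that a Kummer surface is unirational exactly when it is supersingular, so a special fiber can gain unirationality. To our knowledge, the literature does not decide whether a special fiber can lose unirationality, or rational connectedness. One difficulty is that such a fiber is rationally chain connected, so the obstructions coming from zero-cycles, the fundamental group, or the absence of a covering family of rational curves do not apply. This includes the recent obstruction of Church \cite{Chu}.

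More generally, one can ask which constructible subsets of $T$ occur as the set of unirational fibers. We show that there is no restriction, up to a cdh covering of the base. Throughout, $k$ is an algebraically closed field of characteristic $p>2$.

\begin{thm}[See Theorem \ref{loci.5}]
\label{intro.1}
Let $C$ be a constructible subset of a scheme $T$ of finite type over $k$. Then there exist a cdh covering $T'\to T$ and a smooth projective morphism $X\to T'$ with geometrically integral fibers such that for every geometric point $t$ of $T'$, the following are equivalent:
\begin{enumerate}
\item[\textup{(1)}] $t$ lies over $C$.
\item[\textup{(2)}] $X_t$ is unirational.
\item[\textup{(3)}] $X_t$ is rationally connected.
\end{enumerate}
\end{thm}

The covering is composed of Zariski coverings and morphisms of the form $\Bl_Z T\amalg Z\to T$. Over a curve, we have the following explicit form.

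\begin{thm}[See Theorem \ref{loci.3}]
\label{intro.2}
For every integer $d\geq 15$, there exist an open neighborhood $T$ of $0$ in $\A^1$ and a smooth projective family $X\to T$ of $d$-dimensional varieties such that $X_t$ is unirational for every geometric point $t\neq 0$, and $X_0$ is not rationally connected. In particular, $X_0$ is not unirational.
\end{thm}

Singular families with this behavior are classical: a quartic del Pezzo surface degenerates to the cone over an elliptic curve. Both theorems follow from a result that moves such degenerations into smooth families.

\begin{thm}[See Theorem \ref{fam.3}]
\label{intro.3}
Let $T$ be a smooth affine variety with a closed point $o$, let $r\geq n\geq 2$, and let $\delta_1,\ldots,\delta_r\in \cO(T)[y_1,\ldots,y_n]$ be polynomials of degree $1$ such that any $n$ of their linear parts are linearly independent at $o$. Consider the Kummer cover
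\[
R:=\{u_1^2=\delta_1(y),\ldots,u_r^2=\delta_r(y)\}\subset \A_T^{n+r}.
\]
After shrinking $T$ around $o$, there exists a smooth projective family $X\to T$ of varieties of dimension $n+1+3r$ such that a geometric fiber $X_t$ is unirational (resp.\ rationally connected) if and only if $R_t$ is.
\end{thm}

The hyperplanes $\delta_i=0$ may become concurrent, and then $R_t$ becomes singular while $X_t$ stays smooth.

\

The starting point of the proof is that the lines on the quadric $z_3^2-z_1z_2=\delta$ are defined only after adjoining $\sqrt{\delta}$. In \S 2, we combine Artin-Schreier covers of these quadrics into a variety $V$. The lines lift to rational curves on $V$. Conversely, every $\delta_i$ is a square along every rational curve on $V$, although it is not a square in $k(V)$. In \S 3 and \S 4, we compactify $V$ to a log smooth family. The main inputs are the local monodromy of Kloosterman sheaves \cite{Katz} and T.\ Saito's extension theorem for curves \cite{Sai}. In \S 5, we apply the result to cones over elliptic curves and Kummer surfaces.

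The curves $(a^q-a)(b^q-b)=c$ from which $V$ is built are the Artin-Schreier-Mumford curves, see \cite{Sub}. Playing a large Frobenius power against derivatives is a familiar technique, as in St\"ohr-Voloch \cite{SV}. Descent of rational curves along Frobenius also appears in \cite{Chu}.

Our parametrizations are inseparable. We prove nothing about separable unirationality or about characteristics $0$ and $2$.

\subsection*{Notation and conventions}

Varieties are integral. A variety $X$ is \emph{rationally connected} if there is a rational map $N\times \P^1\dashrightarrow X$, with $N$ a variety, such that the induced map $N\times \P^1\times \P^1\dashrightarrow X\times X$ is dominant. This is a birational property, and unirational varieties have it.

For log geometry, see \cite{Kato} and \cite{Ogu}. Log structures are fs and live on the \'etale site, and fiber products of log schemes are fs fiber products. The following symbols are used:

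\begin{tabular}{l|l}
$q$ & a large power of $p$, fixed after Lemma \ref{AS.2}
\\
$L(x)$, $M(x)$ & the additive polynomials $x^q-x$ and $x^{q^2}-x$
\\
$(X,D)$ & $X$ with the log structure of a divisor $D$
\\
$\square$ & the log scheme $(\P^1,\infty)$
\\
$\ell$ & a prime different from $p$
\end{tabular}

\section{Artin-Schreier equations}

In this section, we construct an affine variety that is unirational or rationally connected exactly when a given Kummer cover is.

We set $K:=k(\tau)$ and $K_0:=K^{p^2}$. An element of $K$ generates $K$ over $K_0$ if and only if it is not in $K^p$. In that case, its minimal polynomial has degree $p^2\geq 9$.

For $f\in K$, let $\deg f$ be the degree of its divisor of poles. Then $\deg(f+g)$, $\deg(fg)$, and $\deg(f/g)$ are at most $\deg f+\deg g$. The degree of a root in $K$ of a monic polynomial is at most the sum of the degrees of the coefficients.

Let $Q(z):=z_3^2-z_1z_2$, and let $\langle -,-\rangle$ be the symmetric bilinear form with $\langle z,z\rangle=Q(z)$.

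\begin{lem}
\label{AS.1}
Let $\delta\in K$. If the quadric $Q=\delta$ in $\A_K^3$ contains a line defined over $K$, then $\delta$ is a square in $K$.
\end{lem}
\begin{proof}
A direction vector $v$ of the line satisfies $Q(v)=0$, so $(v_1,v_2)\neq (0,0)$. Hence the line has a $K$-point $z$ with $z_1z_2=0$, and $\delta=z_3^2$.
\end{proof}

\begin{lem}
\label{AS.2}
There exists $q_0\geq p^2$, depending only on $p$, such that the following holds for $q>q_0$. Let $a,b,\sigma,\delta\in K$ satisfy
\[
L(a)L(b)=M(\sigma)^2-\delta.
\]
Assume that $\delta$ is not a square, that $\deg \delta\leq \deg \sigma$, and that $a,b,\sigma$ are not all in $K^p$. Then $\delta\notin K^p$. Moreover, either $\sigma\in K_0$, or $\delta=P(\sigma)$ for some $P\in K_0[\xi]$ of degree $1$ or $2$.
\end{lem}
\begin{proof}
We set
\[
x:=(a,b,\sigma),
\quad
w:=(a^q,b^q,\sigma^{q^2})\in K_0^3,
\quad
h:=\max(\deg a,\deg b,\deg \sigma)>0.
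\]
Below, the constants in $O(h)$ depend only on $p$. The equation says $Q(w-x)=\delta$, i.e.,
\begin{equation}
\label{AS.2.1}
2\langle w,x\rangle=Q(w)+\rho,
\quad
\rho:=Q(x)-\delta.
\end{equation}
Note that $\deg \rho=O(h)$.

Every $f\in K$ is uniquely of the form $\sum_{0\leq m<p^2}f_m\tau^m$ with $f_m\in K_0$. We have $\deg f_m\leq p^2\deg f$, as one sees by writing a quotient of polynomials $f=g/e$ as $ge^{p^2-1}/e^{p^2}$. Expand $x$ and $\rho$ in this way, with $x_m\in K_0^3$. Then \eqref{AS.2.1} gives
\begin{equation}
\label{AS.2.2}
2\langle w,x_m\rangle=\rho_m
\quad
(1\leq m<p^2).
\end{equation}

Suppose that two of the vectors $x_m$ with $m\geq 1$ are linearly independent. Solving the two corresponding equations in \eqref{AS.2.2} by Cramer's rule, we get $w=z+\lambda v$, where $\lambda\in K$, $v\neq 0$, and the entries of $z$ and $v$ have degree $O(h)$. The polynomial $Q(z-x+\xi v)-\delta\in K[\xi]$ is nonzero by Lemma \ref{AS.1}. Its coefficients have degree $O(h)$, and $\lambda$ is a root. Hence $\lambda$ and the entries of $w$ have degree $O(h)$. However, some entry of $w$ has degree at least $qh$. This is a contradiction for $q$ large.

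Therefore $x=x_0+\psi v$ with $0\neq v\in K_0^3$ and $\psi\in K$. The last assumption gives $\psi\notin K^p$. The polynomial $Q(w-x_0-\xi v)\in K_0[\xi]$ takes the value $\delta$ at $\psi$, and it is nonconstant by Lemma \ref{AS.1}. Thus $K=K_0(\psi)$ has degree at most $2$ over $K_0(\delta)$. This extension is purely inseparable and $p>2$, so it is trivial, and $\delta\notin K^p$. If $v_3=0$, then $\sigma\in K_0$. Otherwise, $\psi$ is a polynomial of degree $1$ in $\sigma$ over $K_0$, which gives $P$.
\end{proof}

From now on, we fix a power $q>q_0$ of $p$. This choice works for every algebraically closed field of characteristic $p$.

\begin{prop}
\label{AS.3}
Let $s,\delta,a_j,b_j\in K$ for $j=0,1,2$ satisfy
\[
L(a_j)L(b_j)=M(\sigma_j)^2-\delta,
\quad
\sigma_j:=(s-j)(\delta^2-1).
\]
Then $\delta$ is a square in $K$.
\end{prop}
\begin{proof}
Suppose not. Then $\deg \delta>0$. The difference of two distinct $\sigma_j$ has degree $2\deg \delta$, so at least two of them have degree $\geq \deg \delta$. Denote the corresponding triples by $(a,b,\sigma)$ and $(a',b',\sigma')$. We only keep their two equations and the relation
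\[
\sigma'=\sigma+\nu(\delta),
\]
where $\nu\in k[\xi]$ has degree exactly $2$.

Let $K^{p^m}=k(\tau^{p^m})$ be the smallest field of this form containing both triples. It contains $\delta$, and replacing $K$ with it divides all degrees by $p^m$. Hence we may assume that one of the triples is not contained in $K^p$. Lemma \ref{AS.2} gives $\delta\notin K^p$. Then the other triple is not contained in $K^p$ either, so Lemma \ref{AS.2} applies to both.

Since $\nu(\delta)\notin K_0$, we may assume $\sigma'\notin K_0$ by symmetry. Then $\delta=P_2(\sigma')$ with $P_2\in K_0[\xi]$ of degree $1$ or $2$. If $\sigma\in K_0$, then $\delta$ is a root of $P_2(\sigma+\nu(\xi))-\xi\in K_0[\xi]$, which has degree $2$ or $4$. This contradicts $\delta\notin K^p$.

Otherwise, $\delta=P_1(\sigma)$ with $P_1\in K_0[\xi]$ of degree $1$ or $2$, and so $\sigma\notin K^p$. But $\sigma$ is a root of
\[
P_2\bigl(\xi+\nu(P_1(\xi))\bigr)-P_1(\xi),
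\]
which has degree $2$, $4$, or $8$. This contradicts $p^2\geq 9$.
\end{proof}

For an invertible element $c$ of a $k$-algebra, let $C_c$ be the curve of bidegree $(q,q)$ in $\P^1\times \P^1$ given by $L(a)L(b)=c$. It is smooth. Indeed, the partial derivatives on $\A^2$ are $-L(b)$ and $-L(a)$, the equation near $a=\infty$ is $L(b)(1-a^{1-q})=ca^{-q}$, and $(\infty,\infty)$ is not on the curve. Hence its fibers are geometrically irreducible of genus $(q-1)^2$.

\begin{const}
\label{AS.4}
Let $\delta_1,\ldots,\delta_r\in k[y_1,\ldots,y_n]$ be pairwise non-proportional polynomials of degree $1$. They are independent modulo squares, so $R:=\{u_i^2=\delta_i(y)\}\subset \A^{n+r}$ is a variety, finite over $\A^n$.

Let $\theta_i(s)=f_is+e_i$ with $f_i\in k^*$ and $e_i\in k$. For $1\leq i\leq r$ and $j=0,1,2$, consider the functions
\[
\sigma_{ij}:=(\theta_i(s)-j)(\delta_i^2-1),
\quad
c_{ij}:=M(\sigma_{ij})^2-\delta_i
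\]
of $(y,s)\in \A^{n+1}$. We define
\[
V:=\{(y,s,(a_{ij}),(b_{ij})) : L(a_{ij})L(b_{ij})=c_{ij}\neq 0 \text{ for all }i,j\}.
\]
It is smooth with geometrically irreducible fibers over a dense open subset of $\A^{n+1}$. Hence it is a variety of dimension $n+1+3r$.
\end{const}

\begin{thm}
\label{AS.5}
The variety $V$ is unirational (resp.\ rationally connected) if and only if $R$ is.
\end{thm}
\begin{proof}
Assume $k(V)\subset k(\tau_1,\ldots,\tau_d)$, and factor $\delta_i$ into powers of irreducible polynomials in the $\tau$'s. Consider a factor $g$. It involves some variable $\tau_l$. Let $\Omega$ be an algebraic closure of the field generated over $k$ by the other variables. By Proposition \ref{AS.3}, $\delta_i$ is a square in $\Omega(\tau_l)$. The roots of $g$ in $\Omega$ have multiplicity a power of $p$, which is odd. So $g$ has even exponent in $\delta_i$. Hence every $\delta_i$ is a square in $k(\tau_1,\ldots,\tau_d)$, and $R$ is unirational.

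Assume that $N\times \P^1\dashrightarrow V$ exhibits rational connectedness. Apply Proposition \ref{AS.3} over an algebraic closure of $k(N)$. After replacing $N$ with a generically finite cover, the induced map to $\A^n$ lifts to $R$. Since $R\times R$ is irreducible and finite over $\A^n\times \A^n$, the variety $R$ is rationally connected.

For the converse, let $m_{ij}$ be the coordinates on $\G_m^{3r}$. Consider the finite \'etale cover $Z$ of $R\times \G_m^{3r}\times \A^1$ given by
\begin{equation}
\label{AS.5.1}
L(a_{ij})=m_{ij}(M(\sigma_{ij})-u_i),
\quad
L(b_{ij})=m_{ij}^{-1}(M(\sigma_{ij})+u_i).
\end{equation}
The open subset of $Z$ where all $c_{ij}$ are nonzero surjects onto $V$. Let $F$ be the function field of $R\times \G_m^{3r}$, and set $\lambda_i:=f_i(\delta_i^2-1)\in F^*$. The generic fiber $Z_F$ is a torsor under the subgroup $H\subset \G_{a,F}^{6r+1}$ given by
\[
L(a_{ij})=m_{ij}M(\lambda_is),
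\quad
L(b_{ij})=m_{ij}^{-1}M(\lambda_is).
\]

We claim that $H$ is geometrically connected. It is an $\F_q^{6r}$-torsor over the $s$-line, so it suffices to check that every nontrivial character yields a geometrically nontrivial $\F_p$-torsor. These torsors are
\[
z^p-z=\sum_{i,j}\gamma_{ij}M(\lambda_is),
\quad
\gamma_{ij}:=\alpha_{ij}m_{ij}+\beta_{ij}m_{ij}^{-1},
\]
where $\alpha_{ij},\beta_{ij}\in \F_q$ are not all zero. Over $\overline{F}$, such a torsor is isomorphic to
\[
z^p-z=s\sum_{i,j}\lambda_i\bigl(\gamma_{ij}^{1/q^2}-\gamma_{ij}\bigr).
\]
A summand with $\gamma_{ij}\neq 0$ is transcendental over the field generated by the other summands. So the coefficient of $s$ is nonzero, which proves the claim.

It follows that $Z$ is irreducible, being flat over $R\times \G_m^{3r}$. Over the perfect closure of $F$, the smooth connected one-dimensional unipotent group $H$ is $\G_a$, and its torsors are trivial. Hence $k(V)\subset k(Z)\subset F^{1/p^e}(\tau)$ for some $e$. Now $F^{1/p^e}$ is the function field of the base change of $R\times \G_m^{3r}$ along an automorphism of $k$. So $V$ is unirational (resp.\ rationally connected) if $R$ is.
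\end{proof}

\section{Log smooth models}

In this section, we compactify the system of three equations in Proposition \ref{AS.3} over the $(s,\delta)$-plane. We need the following known results.

\begin{thm}
\label{log.1}
\begin{enumerate}
\item[\textup{(1)}] Let $D$ be a strict normal crossing divisor on a smooth variety $S$, and let $f\colon C\to S-D$ be a smooth proper curve with geometrically connected fibers of genus $\geq 2$. If $R^1f_*\Z/\ell$ is tamely ramified at the generic points of $D$ for every $\ell$, then $f$ extends to a projective log smooth morphism with target $(S,D)$.
\item[\textup{(2)}] Let $X$ be log smooth and of finite type over a smooth variety $T$ with the trivial log structure. Then there is a projective log \'etale morphism $X'\to X$, which is an isomorphism over the locus where the log structure is trivial, such that the scheme underlying $X'$ is smooth over $T$ and the log structure of $X'$ is that of a strict normal crossing divisor.
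\item[\textup{(3)}] A quasi-projective threefold over $k$ with a divisor has a projective log resolution that is an isomorphism over the strict normal crossing locus of the pair.
\end{enumerate}
\end{thm}
\begin{proof}
Since $2$ is invertible, (1) is a case of \cite[Theorem 1]{Sai}. For (2), a log blow-up makes the underlying scheme regular by \cite[Theorem 5.10]{Niz}, and blowing up strata makes the boundary strict. The result is log smooth over $T$ with free characteristic monoids, so it is smooth over $T$ by \cite[Theorem 3.5]{Kato}. For (3), see \cite[Theorem 2.1, Proposition 4.1]{CP1} with \cite{CP2}, and also \cite{CJS}.
\end{proof}

The next lemma is the reason for the exponent $q^2$ in $M$.

\begin{lem}
\label{log.2}
Let $F\supset k$ be a field with a discrete valuation $v$ trivial on $k$. Let $\sigma,\delta\in F$ satisfy $c:=M(\sigma)^2-\delta\neq 0$ and $v(\delta)\geq \min(0,v(\sigma))$. Then $H^1(C_{c,\overline{F}},\Z/\ell)$ is tamely ramified.
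\end{lem}
\begin{proof}
We may assume that $F$ is strictly henselian. Since the $\Z_\ell$-cohomology of a smooth proper curve is torsion free, we may use $\overline{\Q}_\ell$-coefficients. The group $H^1$ is a quotient of $H_c^1$ of the affine part of the curve. This affine part is an $\F_q^2$-torsor over $\G_m$ via $x=L(a)$, so its $H_c^1$ is
\[
\bigoplus_{\alpha,\beta\in \F_q}
H_c^1\bigl(\G_{m,\overline{F}},\cL_\psi(\alpha x+\beta c/x)\bigr),
\]
where $\cL_\psi$ is the Artin-Schreier sheaf of a nontrivial character $\psi$ of $\F_p$.

After rescaling $x$, the summands with $\alpha\beta=0$ are defined over $k$, so they are unramified. Any other summand is the stalk at $\alpha\beta c$ of the rank $2$ Kloosterman sheaf. This sheaf is lisse on $\G_m$ and tame at $0$. The wild inertia at $\infty$ acts on its pullback along $z\mapsto z^2$ as it does on $\cL_\psi(2z)\oplus \cL_\psi(-2z)$. See \cite[4.1.1, 10.4.5]{Katz} for these facts. This settles the case $v(c)\geq 0$.

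If $v(c)<0$, then $v(\sigma)<0$ and $v(\delta/M(\sigma))>0$. Hence $c$ has a square root $M(\sigma)+\epsilon$ in $F$ with $v(\epsilon)>0$. Choose $\gamma\in \F_{q^2}$ with $\gamma^2=\alpha\beta$. The wild inertia acts on our summand through the characters $\cL_\psi(\pm 2\gamma(M(\sigma)+\epsilon))$. Both $2\gamma M(\sigma)=M(2\gamma\sigma)$ and $2\gamma\epsilon$ are of the form $g^p-g$ with $g\in F$. So these characters are trivial.
\end{proof}

\begin{const}
\label{log.3}
Let $B:=\square\times \square$, with coordinates $(s,\delta)$ and boundary $\partial B$. For $j=0,1,2$, we set $\sigma_j:=(s-j)(\delta^2-1)$ and $c_j:=M(\sigma_j)^2-\delta$. Let $\Delta_j\subset B$ be the closure of the affine curve $c_j=0$, and let $\Delta:=\Delta_0\cup \Delta_1\cup \Delta_2$.

The affine curve $c_j=0$ misses the lines $\delta=\pm 1$. Away from them, it is a graph in the coordinates $(\sigma_j,\delta)$. So $\Delta_j$ is irreducible, and $d\delta=-2M(\sigma_j)d\sigma_j$ is nonzero on it. We also have $dc_j=-d\delta$ at the point $(j,0)$. Thus both projections $\Delta_j\to \P^1$ are finite and generically \'etale.

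Near a point of $\partial B$ other than $(j,\infty)$ and $(\infty,\pm 1)$, the function $1/\sigma_j$ is regular and vanishes at the point, and $c_j$ is $\sigma_j^{2q^2}$ times a unit. Hence $\Delta_j$ meets $\partial B$ only at these three points. It contains $(j,\infty)$ because it must meet $\delta=\infty$.

Blow up $(\infty,\pm 1)$. Along the exceptional curves, away from the strict transform of $s=\infty$, the functions $(\sigma_0,\delta)$ are coordinates, and $\sigma_j=\sigma_0-j(\delta^2-1)$. All three curves $\Delta_j$ meet the exceptional curves at the points where $M(\sigma_0)^2=\delta$. At such a point,
\[
dc_j=-2M(\sigma_0)(d\sigma_0-2j\delta\, d\delta)-d\delta.
\]
So the three branches are smooth, pairwise transversal, and transversal to the exceptional curve. Blow up these points too. The fiber over $s=\infty$ is now a reduced strict normal crossing divisor. The strict transforms of $\Delta$ and of $\delta=\infty$ meet it transversally at distinct smooth points.

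Finally, blow up points over $\Delta\cap \{s\neq \infty\}$ until the reduced total transform $D'$ of $\Delta\cup \partial B$ has strict normal crossings. Let $B'$ be the resulting surface with the log structure of $D'$. The morphism of log schemes $B'\to B$ is an isomorphism over $B-\Delta$.

Fix a finite set $\Sigma\subset \A^1(k)$ containing $0,1,2$ such that for $s\in \A^1-\Sigma$, nothing has been blown up and both projections of $\Delta$ are \'etale. By the description of the fiber at infinity, $s\colon B'\to \square$ is log smooth over all of $\square-\Sigma$, including $\infty$.
\end{const}

\begin{prop}
\label{log.4}
There exists a projective morphism of log schemes $G\to B'$ with the following properties.
\begin{enumerate}
\item[\textup{(1)}] Over $B'-D'=\A^2-\Delta$, it is the fiber product of $C_{c_0}$, $C_{c_1}$, and $C_{c_2}$ with the trivial log structure.
\item[\textup{(2)}] $G$ is log smooth over $k$.
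\item[\textup{(3)}] $G\to B$ is log smooth over $B-\Delta$.
\item[\textup{(4)}] $G\to B'$ and $s\colon G\to \square$ are log smooth where $s\notin \Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E_j\subset D'$ be the preimage of $(j,\infty)$, and let $v$ be the valuation of a component of $D'$ not contained in $E_j$. If $v(\delta)<0$, then the center of $v$ on $B$ lies on $\delta=\infty$ and is not $(j,\infty)$. Hence $v(s-j)\leq 0$ and $v(\sigma_j)\leq 2v(\delta)$. So Lemma \ref{log.2} applies to every such $v$.

By Theorem \ref{log.1}(1), $C_{c_j}$ extends to a projective log smooth morphism $S_j^\circ\to B'-E_j$. By Theorem \ref{log.1}(2), we may assume that $S_j^\circ$ is a smooth threefold whose log structure is that of the reduced preimage of $D'$, and that this divisor has strict normal crossings. Take a projective closure over $B'$, and apply Theorem \ref{log.1}(3) to the preimage of $D'$. We obtain a projective morphism $S_j\to B'$ extending $S_j^\circ$ such that $S_j$ is log smooth over $k$.

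We set $G:=S_0\times_{B'}S_1\times_{B'}S_2$. Then (1) holds, and $G\to B'$ is log smooth away from $E_0\cup E_1\cup E_2$. This gives (3) and (4). The $E_j$ are disjoint, so $G\to S_j$ is log smooth over a neighborhood of $E_j$. This gives (2).
\end{proof}

\section{Smooth projective families}

In this section, we prove Theorem \ref{intro.3}, and we keep its notation. We shrink $T$ so that any $n$ of the linear parts of the $\delta_i$ are linearly independent at every point. The idea is to pull back $r$ copies of $G$ with their degenerate loci in general position. The extra variable $s$ makes this possible even when the hyperplanes $\delta_i=0$ are concurrent.

\begin{lem}
\label{fam.1}
There exists a projective log scheme $Y$ over $T$, whose log structure is trivial exactly on an open subset $\A_T^n$, such that each $\delta_i$ extends to a morphism $Y\to \square$ and the following hold for $y\in Y$.
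\begin{enumerate}
\item[\textup{(1)}] If $y\notin \A_T^n$, then at most $n-1$ of the values $\delta_i(y)$ are finite.
\item[\textup{(2)}] Let $I$ be a set of at most $n$ indices such that $\delta_i(y)=\infty$ for at most one $i\in I$. Then $(\delta_i)_{i\in I}\colon Y\to \square^I\times T$ is log smooth at $y$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H=\{y_0=0\}\subset \P_T^n$ be the hyperplane at infinity, and let $\overline{\delta}_i$ be the homogenization of $\delta_i$. Let $Y_i$ be the blow-up of $\P_T^n$ along $y_0=\overline{\delta}_i=0$, with the log structure of the preimage of $H$. Let $Y$ be the fiber product of the $Y_i$ over $(\P_T^n,H)$. The claims are clear on $\A_T^n$.

Assume that $y$ lies over $x\in H$, and set $A:=\{i:\overline{\delta}_i(x)=0\}$. Then $|A|\leq n-1$, and $\delta_i(y)=\infty$ for $i\notin A$. This proves (1).

For (2), choose $l\notin A$ with $I\subset A\cup \{l\}$. The functions $z:=y_0/\overline{\delta}_l=1/\delta_l$ and $x_i:=\overline{\delta}_i/\overline{\delta}_l$ for $i\in A$ are part of a coordinate system over $T$ at $x$. Near $x$, the morphism $Y_i\to \P_T^n$ is an isomorphism for $i\notin A$. For $i\in A$, it is pulled back from the blow-up $\Bl_0\A^2$ of the $(x_i,z)$-plane, with the log structure of the preimage of $z=0$. The morphism
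\[
(x_i/z,z)\colon \Bl_0\A^2\to \square\times (\A^1,0)
\]
is log \'etale. Indeed, it is a strict open immersion on one standard chart and a birational toric morphism on the other. Hence $Y\to \square^A\times (\A^1,0)\times T$ is log smooth at $y$, which proves (2).
\end{proof}

We set $W:=Y\times \square$, with coordinate $s$ on the second factor. Given $\theta_i(s)=f_is+e_i$ with $f_i\in k^*$ and $e_i\in k$, we set
\[
\pi_i:=(\theta_i,\delta_i)\colon W\to B,
\quad
I(w):=\{i:\pi_i(w)\in \Delta\}.
\]

\begin{lem}
\label{fam.2}
After multiplying the $\delta_i$ by suitable elements of $k^*$, the following hold for general $\theta_1,\ldots,\theta_r$ and every closed point $w=(y,s)$ of $W_o$.
\begin{enumerate}
\item[\textup{(1)}] We have $\theta_i(s)\in \Sigma$ for at most one $i$, and $\delta_i(y)=\infty$ for at most one $i\in I(w)$.
\item[\textup{(2)}] If $|I(w)|>n$, then $|I(w)|=n+1$, $w\in \A^{n+1}$, and $\theta_i(s)\notin \Sigma$ for $i\in I(w)$. Moreover, the divisors $\pi_i^{-1}(\Delta)$ on $W_o$ for $i\in I(w)$ are smooth and meet transversally at $w$.
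\end{enumerate}
\end{lem}
\begin{proof}
We work in the fiber over $o$. For general $\theta_i$, the finite sets $\theta_i^{-1}(\Sigma)$ are disjoint. Since $\Delta$ meets $\delta=\infty$ only at the points $(j,\infty)$, we get (1).

Every set $I$ of $n+1$ indices gives a relation $\sum_{i\in I}\alpha_i\delta_i=\beta$ with $\alpha_i\in k^*$ and $\beta\in k$, unique up to a scalar. After a general rescaling of the $\delta_i$, no sum $\sum \pm\alpha_i$ equals $\beta$. Then no point of $\A^n$ satisfies $\delta_i=\pm 1$ for $n+1$ indices.

Assume $|I(w)|>n$. By (1) and Lemma \ref{fam.1}(1), we have $y\in \A^n$. Since $\Delta$ meets $s=\infty$ only where $\delta=\pm 1$, we also have $s\neq \infty$. For a set $I$ of indices, consider
\[
J_I:=\{(y,s,(f_i,e_i)_{i\in I})\in \A^{n+1}\times (\G_m\times \A^1)^I : \pi_i(y,s)\in \Delta\text{ for }i\in I\}.
\]
Since $\delta\colon \Delta\to \P^1$ is finite, the projection of $J_I$ that forgets the $e_i$ is quasi-finite. So $\dim J_I\leq n+1+|I|$. If $|I|\geq n+2$, then $J_I$ does not dominate $(\G_m\times \A^1)^I$.

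Let $|I|=n+1$. It suffices to show that the points of $J_I$ at which (2) fails form a set of dimension at most $2n+1$. If some $\theta_i(s)$ is in $\Sigma$, then $y$ lies in a fixed finite union of hyperplanes, since $s\colon \Delta\to \P^1$ is finite. This gives the bound for such points.

At the other points, $\Delta$ is smooth at $\pi_i(w)$ with conormal vector $d\delta-\rho_i\,ds$, where $\rho_i\in k^*$. For fixed $y$, there are only finitely many possibilities for $\rho_i$. The pullbacks $d\delta_i-\rho_if_i\,ds$ are linearly dependent only if $\sum_{i\in I}\alpha_i\rho_if_i=0$. So for fixed $y$, the vector $(f_i)$ lies in a finite union of hyperplanes. This gives the bound again.
\end{proof}

\begin{thm}
\label{fam.3}
After shrinking $T$ around $o$, there exists a smooth projective morphism $X\to T$ with geometrically integral fibers of dimension $n+1+3r$ such that for every geometric point $t$, the variety $X_t$ is unirational (resp.\ rationally connected) if and only if $R_t$ is.
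\end{thm}
\begin{proof}
Rescaling the $\delta_i$ does not change $R$ up to isomorphism, so we make the choices in Lemma \ref{fam.2}. For a set $I$ of indices, we set
\[
X_I:=W\times_{B^I}G^I
\]
using the morphisms $\pi_i$. Let $\widetilde{X}:=X_{\{1,\ldots,r\}}$, which is projective over $T$.

We claim that $\widetilde{X}\to T$ is log smooth at the points over any closed point $w=(y,s)$ of $W_o$. Set $I:=I(w)$. By Proposition \ref{log.4}(3), $\widetilde{X}\to X_I$ is log smooth over a neighborhood of $w$. So it suffices to treat $X_I$.

Assume $|I|\leq n$. By Lemmas \ref{fam.1}(2) and \ref{fam.2}(1), the morphism $W\to \square^I\times \square\times T$ is log smooth at $w$. Let $G_I$ be the fiber product over $\square$ of the morphisms $\theta_i^{-1}\circ s\colon G\to \square$ for $i\in I$. By base change, $X_I\to G_I\times T$ is log smooth at the points over $w$. By Lemma \ref{fam.2}(1) and Proposition \ref{log.4}(4), at most one factor of $G_I$ fails to be log smooth over $\square$ near the point $s$. That factor is log smooth over $k$ by Proposition \ref{log.4}(2). Hence so is $G_I$ near the fiber over $s$.

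Assume $|I|>n$. By Lemma \ref{fam.2}(2), over a neighborhood of $w$, the log scheme $W\times_{B^I}(B')^I$ is $W$ with the log structure of the divisor $\sum_{i\in I}\pi_i^{-1}(\Delta)$, and this divisor has normal crossings relative to $T$. So it is log smooth over $T$. By Proposition \ref{log.4}(4), $X_I$ is log smooth over it. This proves the claim.

The log smooth locus is open and $\widetilde{X}\to T$ is proper. After shrinking $T$, we may therefore assume that $\widetilde{X}\to T$ is log smooth. Let $X\to \widetilde{X}$ be given by Theorem \ref{log.1}(2). Then $X\to T$ is smooth, projective, and log smooth.

A geometric fiber $X_t$ is log smooth over a field, so the locus where its log structure is trivial is dense. By Proposition \ref{log.4}(1), this locus is the fiber product of the curves $C_{c_{ij}}$ over the open subset of $\A^{n+1}$ where all $c_{ij}$ are nonzero. Hence $X_t$ is integral and birational to the variety $V$ of Construction \ref{AS.4} over the field of $t$. Now apply Theorem \ref{AS.5} over that field.
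\end{proof}

\section{Unirational loci}

In this section, we apply Theorem \ref{fam.3} to Kummer covers that degenerate to cones.

\begin{const}
\label{loci.1}
Let $n\in \{2,3\}$, and let $x_1,\ldots,x_{2n}\in k$ be distinct. We set $l_i(y):=\sum_{\nu=1}^n x_i^{\nu-1}y_\nu$. Any $n$ of these forms are linearly independent. For $f\in k$, let $R(x,f)$ be the Kummer cover associated with
\[
\delta_i:=l_i\quad (i<2n),
\qquad
\delta_{2n}:=l_{2n}+f.
\]
For $m\in \{2n-1,2n\}$, let $P_m\subset \P^{m-1}$ be defined by imposing on $u_1^2,\ldots,u_m^2$ the linear relations among $l_1,\ldots,l_m$. It is an intersection of $m-n$ diagonal quadrics. At most $n-1$ coordinates vanish at any of its points, and all maximal minors of the matrix of relations are nonzero. So $P_m$ is smooth of dimension $n-1$.

For $n=2$, $P_3$ is a conic and $P_4$ is a curve of genus $1$. For $n=3$, $P_5$ is a quartic del Pezzo surface and $P_6$ is a K3 surface.
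\end{const}

\begin{lem}
\label{loci.2}
If $f\neq 0$, then $R(x,f)$ is rational. The variety $R(x,0)$ is birational to $P_{2n}\times \P^1$.
\end{lem}
\begin{proof}
The variety $R(x,0)$ is the affine cone over $P_{2n}$. In general, forgetting $u_{2n}$ maps $R(x,f)$ to the affine cone over the rational variety $P_{2n-1}$. The generic fiber of $R(x,f)\dashrightarrow P_{2n-1}$ is birational to a conic $u_{2n}^2=\gamma z^2+f$ with $\gamma\neq 0$. If $f\neq 0$, this conic is smooth and has the rational point $(z,u_{2n})=(0,\sqrt{f})$.
\end{proof}

\begin{thm}
\label{loci.3}
For every integer $d\geq 15$, there exist an open neighborhood $T$ of $0$ in $\A^1$ and a smooth projective family $X\to T$ of $d$-dimensional varieties such that $X_t$ is unirational for every geometric point $t\neq 0$, and $X_0$ is not rationally connected.
\end{thm}
\begin{proof}
Take $n=2$, fix $x$, and apply Theorem \ref{fam.3} to the family $R(x,t)$ at $t=0$. The fibers have dimension $2+1+12=15$. A variety dominating a curve of genus $1$ is not rationally connected, so Lemma \ref{loci.2} gives the claim for $d=15$. In general, take the product with $\P^{d-15}$.
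\end{proof}

\begin{prop}
\label{loci.4}
There exist an open neighborhood $U$ of the origin in $\A^2$ and a smooth projective family of varieties over $U$ whose geometric fiber at $(f,g)$ is unirational if $f\neq 0$ or $g=0$, and is not rationally connected otherwise.
\end{prop}
\begin{proof}
Take $n=3$. The surface $P_6$ is the Kummer K3 surface of the Jacobian $J(x)$ of the curve $\eta^2=\prod_{i=1}^6(\xi-x_i)$, see \cite[Chapter 16]{CF}. By \cite[Theorem 1.1]{Sh77}, the following are equivalent: $P_6$ is unirational, $P_6$ has Picard number $22$, and $J(x)$ is supersingular. The Picard number of a uniruled surface equals its second Betti number \cite{Sh74}. So $P_6$ is not rationally connected if $J(x)$ is not supersingular.

The supersingular locus in the moduli space of principally polarized abelian surfaces is closed of dimension $1$, and only finitely many of its points are products of elliptic curves, see \cite{KO}. Hence there exists $x$ such that $J(x)$ is supersingular. For general $x'\in k^6$, the Jacobian $J(x+gx')$ is supersingular for only finitely many values of $g$.

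Apply Theorem \ref{fam.3} to the family $R(x+gx',f)$ at the origin, and remove the nonzero supersingular values of $g$ from the base. Lemma \ref{loci.2} gives the claim.
\end{proof}

\begin{thm}
\label{loci.5}
Let $C$ be a constructible subset of a scheme $T$ of finite type over $k$. Then there exist a cdh covering $T'\to T$ and a smooth projective family of varieties over $T'$ whose geometric fibers are unirational over $C$ and not rationally connected over $T-C$.
\end{thm}
\begin{proof}
Write $T-C$ as a finite union of sets $Z_\nu-Z_\nu'$, where $Z_\nu$ and $Z_\nu'$ are closed subschemes. After pulling back along the cdh coverings $\Bl_{Z_\nu}T\amalg Z_\nu\to T$, the ideals of all $Z_\nu$ are locally principal. Passing to a Zariski covering and reindexing, we may assume
\[
T-C=\bigcup_{\nu=1}^m\{f_\nu=0,\ g_\nu\neq 0\}
\]
for some functions $f_\nu$ and $g_\nu$ on $T$.

It remains to construct the family near a closed point $t$. Let $U$ be as in Proposition \ref{loci.4}. Discard the indices with $f_\nu(t)\neq 0$. If $g_\nu(t)\neq 0$, replace $g_\nu$ with a constant $c\in k^*$ such that $(0,c)\in U$. Neither step changes the above union near $t$, and now every $(f_\nu,g_\nu)$ maps a neighborhood of $t$ into $U$.

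Pull back the family of Proposition \ref{loci.4} along each of these maps, and take the fiber product over $T$. Over $C$, every factor is unirational, and so is the product. Over $T-C$, some factor is not rationally connected, so neither is the product.
\end{proof}

\end{document}
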